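\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{Rq}[prop]{Remark}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\A}{\mathcal A}
\newcommand{\Ab}{\overline{\mathcal A}}
\newcommand{\HH}{\mathcal H}
\newcommand{\J}{\mathcal J}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\R}{\mathcal R}
\newcommand{\Sk}{\mathcal S}
\newcommand{\Sy}{\mathfrak S}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\GG}{\mathfrak G}
\newcommand{\kk}{\Bbbk}
\newcommand{\La}{\Lambda}
\newcommand{\Zb}{\overline Z}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Alt}{Alt}

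\title{Torsion in chord diagrams from knotted trivalent graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The abelian group of chord diagrams modulo the four-term and one-term relations is shown to have $p$--torsion for every prime $p\ge5$, in infinitely many degrees. So there are weight systems modulo $p$ that come from no integral weight system. The proof compares two invariants of adjoint-colored trivalent graphs drawn around an axis: the Kontsevich integral, and a trace twisted by an outer automorphism of order $p$.
\end{abstract}

\maketitle

\section*{Introduction}

Kontsevich's theorem describes the rational Vassiliev invariants of knots by chord diagrams modulo the four-term relation. That relation is defined over $\ZZ$, and it is a long-standing question whether the resulting abelian group has torsion; for the background see \cite{BN,CDM,Oh}. Kneissler's computations \cite{Kn0} found no $2$--torsion among primitive diagrams up to degree $12$. Some $2$--torsion has been found by computer for string links with two strands (see \cite{St}). For knots, as far as we know, no torsion of any order was known. We show that every prime $p\geq5$ occurs.

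Our starting point is two papers of Patureau-Mirand. In \cite{PM1} he studies invariants that escape the Lie algebra constructions. His tools are the adjoint Kontsevich integral of knotted trivalent graphs, Vogel's algebra $\La$ and a quantum Jacobi relation. In \cite{PM2} he uses $\La$ to show that the ``hair'' map has a kernel: the holonomy around a knot carries information that its Taylor expansion loses. We turn a phenomenon of this kind into torsion.

We draw trivalent graphs around a straight axis and evaluate them in two ways. The first is the Kontsevich integral, which treats the holonomy around the axis as an exponential. The second uses the Lie algebra $\sll_4^{\oplus p}$ and takes for holonomy the cyclic permutation $\sigma$ of the factors. This is an algebraic form of passing to the $p$--fold cyclic cover, as in Garoufalidis and Kricker \cite{GK}. Since $(\sigma-1)^p\equiv0$ modulo $p$, the second invariant is of finite type modulo each power of $p$. If chord diagrams had no $p$--torsion, it would be determined by the first one.

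It is not. We build a connected diagram $\Pi$ on two strands that passes freely through any other strand, but on which $\sigma$ acts nontrivially. This uses a relation between ladders due to Kneissler \cite{Kn1,Kn2}, who generalized a conjecture of Vogel. The main point is that $\Pi$ can be written in terms of tangles, up to degree $n$, with denominators that grow only polynomially in $n$.

The proof does not treat the primes $2$ and $3$, and it does not exhibit a torsion element explicitly.

\section{Statement of the results}

Let $\A=\bigoplus_n\A_n$ be the abelian group of chord diagrams on a circle modulo the four-term relation. Let $\Ab=\bigoplus_n\Ab_n$ be its quotient by the diagrams with an isolated chord.

\begin{theo}\label{main}
Let $p\ge5$ be a prime. For infinitely many $n$, both $\Ab_n$ and $\A_n$ contain an element of order $p$. If $p$ is large enough, one of these $n$ is at most $200p$.
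\end{theo}

\begin{coro}\label{cor}
For every prime $p\geq5$ and infinitely many $n$, some weight system $\Ab_n\to\FF_p$ is not the reduction of a weight system $\Ab_n\to\ZZ$. For these $n$, at least one of the following holds.
\begin{enumerate}
\item Some weight system $\Ab_n\to\FF_p$ is the symbol of no $\FF_p$--valued Vassiliev invariant.
\item Some $\FF_p$--valued Vassiliev invariant of order $n$ is not the reduction of an integer-valued invariant of order at most $n$.
\end{enumerate}
\end{coro}

From now on $p\ge5$ is fixed. Let $\kk=\ZZ_p[h]/(h^{50})$, with $h$ of degree $1$; the exponent is chosen because $\Pi$ starts in degree $49$. For each $n\ge49$ we define in Section~\ref{axis} a $\kk$--module $\Sk_n$ spanned by trivalent graphs around an axis. It has a filtration with quotients $\gr_j\Sk_n$, $0\le j\le n$, and the Kontsevich integral gives a filtered map
$$\Zb:\Sk_n\longrightarrow(\Ab\otimes\kk\otimes\QQ)/(\text{degree}>n).$$
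The theorem follows from three propositions.

\begin{prop}\label{Pgr}
For $j\le n$ there is a surjection $(\Ab\otimes\kk)_j\to\gr_j\Sk_n$ whose composite with $\gr_j\Zb$ is the natural map $(\Ab\otimes\kk)_j\to(\Ab\otimes\kk)_j\otimes\QQ$.
\end{prop}

\begin{prop}\label{Pv}
The twisted trace defines a $\kk$--linear map $v:\Sk_n\to\kk/p^{b_n}\kk$, where $b_n=\max\big(0,\lceil(n-146)/p\rceil-147\big)$.
\end{prop}

\begin{prop}\label{Pkappa}
There is $\kappa_n\in\Sk_n$ with $\Zb(\kappa_n)=0$ and
$$v(\kappa_n)=p^{49\lfloor\log_pn\rfloor+1}\,\varepsilon\,h^{49}.$$
Here $\varepsilon\in\ZZ_p$ is nonzero and independent of $n$. It is a unit if $p$ is large enough.
\end{prop}

\section{Jacobi diagrams}

\subsection{The algebra $\La$}

Until Section~\ref{trees}, coefficients are rational. The degree of a Jacobi diagram is half its number of trivalent vertices, and a hat denotes completion for the degree. Let $F(m)$ be the space of connected diagrams with $m$ numbered legs and at least one trivalent vertex, modulo AS and IHX.

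We use the following results of Vogel \cite{Vo}, recalled in \cite[Section 3.2]{PM1}. The antisymmetric part $\La$ of $F(3)$ is a commutative graded algebra. It acts on each $F(m)$ by insertion at any trivalent vertex. The module $F(2)$ is free on the bubble, and inserting a bubble on an edge multiplies by $2t$, where $t\in\La$ is the triangle. In particular, inserting an element of $F(2)$ on any edge of a diagram in $F(m)$ multiplies it by an element of $\La$.

We write diagrams with indices, a repeated index being an edge. The antisymmetric symbol $f_{abc}$ stands for $\sqrt{-1}$ times a vertex. This factor is harmless in homogeneous identities, and it makes the planar bubble and the planar rung equal to
$$f_{abc}f_{abd}=2t\,\delta_{cd},\qquad\psi(1,2;3,4)=f_{13a}f_{24a}.$$
For two legs $i,j$ of a diagram, let $P_{ij}$ exchange them and let $\psi_{ij}$ add a rung between them. Let $Y^*_{ij}$ join them at a vertex with one new leg, and let $Y_{ij}$ split that leg in two again. The IHX relation gives
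\begin{equation}\label{basic}
\sum_{j\ne i}\psi_{ij}=2t,\qquad\psi_{ij}(1-P_{ij})=Y_{ij}Y^*_{ij},\qquad\psi_{ij}Y_{ij}=t\,Y_{ij}.
\end{equation}

\subsection{Ladders}

On two strands put $S=1+P$ and $S_n=\psi^nS$. The diagram $S_n(1,2;3,4)$ is symmetric in $1,2$, in $3,4$, and under exchange of the two pairs. For $n\ge1$,
\begin{equation}\label{lambda}
S_n(1,2;3,4)f_{23y}=\lambda_nf_{14y},\qquad\lambda_n=2x_n-t^n,
\end{equation}
where $x_n\in\La$ are Vogel's ladder elements. One has $\lambda_1=3t$ and $\lambda_2=t^2$. Let $\La_0\subset\La$ be the subalgebra generated by the $\lambda_n$. Define elements of $F(6)$ by
$$\alpha_{rs}=(1+P_{34})\big(S_r(1,2;3,m)S_s(m,4;5,6)-S_s(1,2;3,m)S_r(m,4;5,6)\big).$$

\begin{theo}[Kneissler; {\cite[(39)]{Kn1}, \cite[Section 2]{Kn2}}]\label{Kn}
In $F(6)$,
\begin{align*}
3\alpha_{35}={}&9t\alpha_{34}+3t\alpha_{25}-9t^2\alpha_{24}+6t^2\alpha_{15}+(4t^3+2x_3)\alpha_{23}\\
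&-18t^3\alpha_{14}+4t(4t^3-x_3)\alpha_{13}+8t^2(x_3-t^3)\alpha_{12}.
\end{align*}
\end{theo}

Move all terms to the left and replace $\alpha_{rs}$ by $a^rb^s-a^sb^r$. The resulting polynomial factors as
$$H(a,b)=ab(b-a)(a-2t)(b-2t)\big[3(a+b-2t)(a+t)(b+t)+8t^3-2x_3\big].$$
Put
$$E=\psi^2(\psi-2t)S,\qquad\gamma_j=\lambda_{j+3}-t\lambda_{j+2}-2t^2\lambda_{j+1}\quad(j\ge0).$$

\begin{lem}\label{cubic}
For each $j\geq0$ there is a polynomial $g_j\in\La_0[x]$ of degree at most $3$, with coefficient $-3\gamma_j$ on $x^3$, such that $g_j(\psi)E=0$ in $F(4)$.
\end{lem}

\begin{proof}
Apply $\psi_{56}^j$ to Theorem~\ref{Kn} and contract with $f_{35y}f_{46z}$. By \eqref{lambda},
$$S_r(1,2;3,m)S_{s+j}(m,4;5,6)f_{35y}f_{46z}=\lambda_{s+j}S_{r+1}(1,2;y,z).$$
The term with $3$ and $4$ exchanged gives the same result. Hence $\psi\,\langle b^jH(\psi,b)\rangle S=0$, where $\langle\ \rangle$ replaces $b^n$ by $\lambda_n$. Write $\langle b^jH(x,b)\rangle=x(x-2t)g_j(x)$. The coefficient of $x^3$ in $g_j$ is $-3\langle b^{j+1}(b-2t)(b+t)\rangle=-3\gamma_j$.
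\end{proof}

\begin{lem}\label{ideal}
The ideal $\mathfrak I\subset\La_0$ generated by the $\gamma_j$ contains every homogeneous element of $\La_0$ killed by the $\sll_2$ character.
\end{lem}

\begin{proof}
For $\sll_2$ one has $(\psi-2t)(\psi+t)S=0$, so the character kills $\mathfrak I$. It does not kill $t$. Finally $\La_0/\mathfrak I$ is generated by $t$, since $\lambda_1=3t$ and $\lambda_2=t^2$.
\end{proof}

Let $\M\subset F(4)$ be the $\La_0$--module spanned by the trees and by the $S_n$, $n\geq1$, with their legs numbered in all possible ways. The next lemma is a variant of Vogel's ladder calculus.

\begin{lem}\label{module}
The module $\M$ is stable under all $P_{ij}$ and $\psi_{ij}$. Antisymmetrizing three legs kills $\M$. Gluing two legs together maps $\M$ into $\La_0\cdot\text{bubble}$.
\end{lem}

\begin{proof}
By \eqref{basic}, $\psi_{12}=\psi_{34}$ on $F(4)$. So there is one operator $\psi_x$ for each of the three ways $x$ of pairing the legs, and their sum is $2t$. These operators send trees into $\M$, because $2\psi^2=S_2+t\,YY^*$.

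Fix $n$, and let $S^x$ be the copy of $S_n$ with pairing $x$. Then $\psi_xS^x\in\M$. Let $\{x,y,z\}$ be the three pairings. Transposing a pair of $x$ exchanges $S^y$ and $S^z$. So by \eqref{basic} and \eqref{lambda}, $\psi_x(S^y-S^z)$ is $\pm\lambda_n$ times a tree. Let $\eta_x$ be the common class of $\psi_xS^y$ and $\psi_xS^z$ modulo $\M$. Then $\eta_x+\eta_y$ is the class of $(2t-\psi_z)S^z$, which is zero. This holds for all $x\ne y$, so every $\eta_x$ vanishes.

Any three legs of $S_n$ include a symmetric pair, and trees satisfy IHX. This gives the second claim. Gluing two legs of $S_n$ gives $2(2t)^{n-1}$ or $\lambda_{n-1}$ times the bubble, with $\lambda_0=-1$. Gluing two legs of a tree gives a bubble up to sign, or zero.
\end{proof}

\subsection{An invariance lemma}

For $\xi\in\widehat F(4)$, attach a new leg $0$ to the first pair of legs:
$$\nabla\xi=f_{01a}\,\xi(a,2;3,4)+f_{02a}\,\xi(1,a;3,4)\in\widehat F(5).$$

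\begin{lem}\label{inv}
Suppose that $\xi$ has the symmetries of $S_n$ and that $\psi\xi=2t\xi$. If $G\in\widehat\La[x]$ satisfies $G(\psi)S=0$, then $G(-t)\nabla\xi=0$.
\end{lem}

\begin{proof}
Write $V_{12|34}=\nabla\xi$ and define $V_{ij|kl}$ by renumbering the five legs. It depends only on the two unordered pairs. By IHX and AS respectively,
$$V_{12|34}=-V_{34|12},\qquad V_{12|34}+V_{20|34}+V_{01|34}=0.$$
The space defined by these generators and relations is the first cohomology of the Petersen graph, so it has dimension $6$.

Let $U$ be the standard representation of $\Sy_5$, spanned by $u_0,\dots,u_4$ with $\sum u_i=0$. The vectors $u_0\wedge(u_1+u_2)$ and their permutations satisfy the same relations. Since $\bigwedge^2U$ is irreducible of dimension $6$, there is an equivariant map
$$\textstyle\phi:\bigwedge^2U\to\widehat F(5),\qquad\phi\big(u_0\wedge(u_1+u_2)\big)=\nabla\xi.$$

We have $Y^*_{01}\nabla\xi=(2t-\psi)\xi=0$. So $Y^*_{01}\phi$ kills
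$$(1-P_{01})\big(u_0\wedge(u_1+u_2)\big)=-(u_0-u_1)\wedge(u_3+u_4).$$
Permuting $2,3,4$, these vectors span the part of $\bigwedge^2U$ that is antisymmetric under $P_{01}$. Hence $Y^*_{01}\phi=0$, and by symmetry $Y^*_{ij}\phi=0$ for all $i,j$.

Let $w=\phi(u_2\wedge u_3+u_3\wedge u_4+u_4\wedge u_2)$. It is symmetric in $0,1$ and antisymmetric in $2,3,4$. By \eqref{basic} and the last paragraph, $\psi_{23},\psi_{34},\psi_{24}$ kill $w$. Sum the first relation of \eqref{basic} over $i=0,1$ and subtract its sum over $i=2,3,4$. This gives $2\psi_{01}w=(4t-6t)w$. So $\psi_{01}w=-tw$, and applying $G(\psi)S=0$ to the legs $0,1$ gives $G(-t)w=0$. By irreducibility, $G(-t)\phi=0$.
\end{proof}

\subsection{Diagrams without trees}\label{trees}

In this subsection the coefficients are $\ZZ_p$. Let $\J(m)$ be the module of Jacobi diagrams with $m$ ordered legs and no closed component, modulo AS and IHX. Let $s_i$ exchange the legs $i$ and $i+1$, and let $\mu_i$ merge them. By \cite{BN}, $\A\otimes\ZZ_p$ is the quotient of $\bigoplus_m\J(m)$ by the STU relations $D=s_iD+\mu_iD$. The legs are thought of as attached to a line, and these attaching points count in the degree. The one-chord diagram is denoted by $\theta$.

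Let $\J'(m)\subset\J(m)$ be spanned by the diagrams in which no component is a tree. Let $\HH$ be the quotient of $\bigoplus_m\J'(m)$ by the STU relations with $D\in\J'(m)$.

\begin{prop}\label{PBW}
The natural map $\HH\to\Ab\otimes\ZZ_p$ is an isomorphism. In particular $\Ab\otimes\ZZ_p$ embeds in $\A\otimes\ZZ_p$.
\end{prop}

\begin{proof}
As an $\Sy_m$--module, $\J(m)=\J'\oplus\J^s\oplus\J^t$. Here $\J^t$ is spanned by the diagrams having a tree component with a trivalent vertex. The remaining diagrams with a tree component, necessarily a single edge, span $\J^s$.

Modulo diagrams with fewer legs, the order of the legs is irrelevant in $\A$. A diagram in $\J^t$ has two legs at a common vertex, and exchanging them changes its sign. By induction on $m$, the products $D\theta^j$ with $D\in\J'$ therefore span $\A\otimes\ZZ_p$. It now suffices to construct maps $\Theta:\J(m)\to\HH$ that satisfy STU, are the natural maps on $\J'$, and kill $D\theta^j$ for $D\in\J'$ and $j\ge1$.

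Suppose $\Theta$ is constructed for fewer than $m$ legs. The maps $\Theta\mu_i$ are compatible with the Coxeter relations, by AS, IHX and the STU relations already known. This is the usual verification in the proof of the Poincar\'e--Birkhoff--Witt theorem for diagrams \cite{BN}. So there are maps $c_g:\J(m)\to\HH$, $g\in\Sy_m$, with
$$c_{s_i}=\Theta\mu_i,\qquad c_{gg'}(D)=c_g(g'D)+c_{g'}(D).$$
We must find $\Theta$ with $c_g(D)=\Theta(D)-\Theta(gD)$. On $\J'$ the natural map does this.

The module $\J^s$ is the sum over $j\ge1$ of the modules induced from $\J'(m-2j)\theta^j$ along the subgroup $\Sy_{m-2j}\times(\Sy_2\wr\Sy_j)$. For $g$ in the first factor, $c_g(D\theta^j)=0$ by induction. On the second factor, $g\mapsto c_g(D\theta^j)$ is a homomorphism. It vanishes, since that group is generated by involutions. So we may put $\Theta(gD\theta^j)=-c_g(D\theta^j)$ for all $g\in\Sy_m$.

It remains to show that $H^1(\Sy_m,\Hom(\J^t,\HH))=0$. Write $\J^t=L/L'$, where $L$ is spanned by diagrams modulo AS only and $L'$ by the IHX relators. The module $L$ is a sum of modules induced from sign characters of the stabilizers of graphs. In each stabilizer, the transpositions of two legs at a common vertex generate a normal subgroup. It is a product of copies of $\Sy_2$ and $\Sy_3$, so its order is prime to $p$, and the character is nontrivial on it. Hence $\Hom(L,\HH)$ has no cohomology, and our $H^1$ embeds in $\Hom_{\Sy_m}(L',\HH)$.

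Regard an IHX relator as a graph with one $4$--valent vertex; it is alternating in the four edges there. This graph has a tree component with an internal vertex, hence two legs at a common vertex. Exchanging them changes the sign of the relator. So $\Hom_{\Sy_m}(L',\HH)=0$.
\end{proof}

\section{The Kontsevich integral of trivalent tangles}

\subsection{The functor $Z$}

A trivalent tangle is a tangle with trivalent vertices, framed so that it is the core of an oriented ribbon surface. Its edges are not oriented, and its ends are bracketed. We use the Kontsevich integral of such tangles \cite{MO,BS} in the adjoint form of \cite[Section 3.2]{PM1}: it is built from an even rational horizontal associator, and the edges of the tangle are then regarded as edges of a Jacobi diagram. We also allow one oriented strand, the axis, which remains a solid line.

This gives a monoidal functor $Z$ to the completed category of Jacobi diagrams. We need the following properties (see also \cite{LM}).
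\begin{enumerate}
\item[(Z1)] One of the two crossings, $\beta$, has $Z(\beta)=Pe^{\psi/2}$. A curl $\vartheta$ has $Z(\vartheta)=e^{\pm t}$. A change of brackets is sent to the associator. For crossings and rebracketings of bundles, chords are summed over the strands of each bundle.
\item[(Z2)] A cup, a cap or a vertex is sent to the corresponding diagram, with a fixed series in $1+\widehat F(2)$ inserted on its edges. The value of the vertex may be rescaled by any element of $\widehat\La$ with constant term $1$.
\item[(Z3)] For a tangle without vertices, $Z$ comes from a series of chord diagrams on the tangle. Deleting a strand amounts to discarding the diagrams that have a chord on it.
\end{enumerate}

Write $T=\beta^2$. Let $Y$ be the vertex with two lower ends, and let $I$ be its composite with the vertex with two upper ends. Then $Z(I)$ is $\psi(1-P)$ times an element of $\widehat\La$ with constant term $1$. So is $(e^\psi-1)(1-P)$, by \eqref{basic}. We rescale the vertex so that
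\begin{equation}\label{norm}
Z(I)=(e^\psi-1)(1-P).
\end{equation}

Only finitely many rational coefficients of the associator and of the series in (Z1) and (Z2) occur in degree at most $49$. So there is an integer $C\geq0$ with the following property: for $j\le49$, the terms of degree $j$ in the value of any tangle have coefficients in $p^{-Cj}\ZZ_p$. We take $C=0$ for all but finitely many $p$.

\begin{lem}\label{bend}
Let $\xi$ be a series in $\psi$ and $P$, divisible by $\psi$, with coefficients in $\La_0$. Bend its lower right end upwards using the value of a cup, and choose any brackets on the three upper ends. The result lies in $u\,\widehat\M$, for a fixed unit $u\in\widehat\La$.
\end{lem}

\begin{proof}
Apart from the insertion (Z2), the result is a series of words in the $\psi_{ij}$ and $P_{ij}$ applied to two disjoint edges. Each word contains a rung that connects these edges. Earlier rungs only create bubbles, so after the first connecting rung we have a tree times a power of $2t$. Now apply Lemma~\ref{module}.
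\end{proof}

\subsection{Integral forms of the Jacobi relations}

The relations below play the role of the quantum Jacobi relation of \cite{PM1}. They hold for the universal invariant and have coefficients in $\ZZ_p$. Let $B$ be obtained from the antisymmetrizer $\Alt\in\ZZ_p[\Sy_3]$ by lifting each permutation to a braid.

\begin{lem}\label{rel}
For every $N\ge1$, the following combinations of tangles are sent by $Z$ to series with no term of degree less than $N$:
\begin{align*}
&\text{\rm(R1)}\quad\Big(\frac{1-\vartheta}2\Big)^N,&&\text{\rm(R2)}\quad Y\Big(\frac{1+\beta}2\Big)^N,\\
&\text{\rm(R3)}\quad\Big(\frac{1-\beta}2\Big)^N\big(2(T-1)-I\big),&&\text{\rm(R4)}\quad B^N\big((T-1)\otimes1\big)(1\otimes\cup).
\end{align*}
\end{lem}

\begin{proof}
The first two follow from $Z(\vartheta)=e^{\pm t}$ and $Z(Y\beta)=-e^{t/2}Z(Y)$. By \eqref{norm}, $Z(2(T-1)-I)=(e^\psi-1)S$, and $Z(\beta)$ acts on this as $e^{\psi/2}$. This gives (R3). In (R4), $Z(B)^N$ is applied to an element of $u\widehat\M$, by Lemma~\ref{bend}. The operator $Z(B)$ preserves $u\widehat\M$. Its part of degree zero is $\Alt$, which kills $\M$. So $Z(B)$ raises the degree.
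\end{proof}

\subsection{The element $\Pi$}

Let $\xi$ be a series in $\psi$ and $P$, divisible by $\psi$, with coefficients in $\widehat\La$. Close its right strand using the values of a cup, a cap and the necessary rebracketings. This gives an element of $\widehat F(2)$, whose insertion on an edge multiplies by some $m(\xi)\in\widehat\La$. The map $m$ is $\widehat\La$--linear. Put $m_i=m(\psi^iE)$ and
$$\Delta(x)=\det\begin{pmatrix}m_0&m_1&m_2&m_3\\m_1&m_2&m_3&m_4\\m_2&m_3&m_4&m_5\\1&x&x^2&x^3\end{pmatrix},\qquad Q(x)=(m_1+tm_0)\,\Delta(x).$$
Finally put
$$\Pi=t^3\,Q(-t)\,\psi^2Q(\psi)\,S\in\widehat F(4).$$

\begin{prop}\label{Pi}\
\begin{enumerate}
\item $\nabla\Pi=0$.
\item $\Pi$ has no term of degree less than $49$. For $\sll_4$ with its trace form, the term of degree $49$ is an endomorphism of $\sll_4^{\otimes2}$ whose trace $\tau\in\QQ$ is nonzero.
\item Let $a_n=49\lfloor\log_pn\rfloor$. There is a $\ZZ_p$--linear combination $\xi_n$ of tangles on two strands such that $Z(\xi_n)=p^{a_n}\Pi$ in degrees at most $n$.
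\end{enumerate}
\end{prop}

\begin{proof}
(1) By Lemma~\ref{cubic} and the linearity of $m$, the coefficients of $g_j$ give a linear relation between the columns of the matrix defining $\Delta$, once its last row is replaced by $(E,\psi E,\psi^2E,\psi^3E)$. Hence $\gamma_j\Delta(\psi)E=0$ for all $j$.

Next, $m_1+tm_0=m\big(\psi^2(\psi-2t)(\psi+t)S\big)$. By Lemmas~\ref{bend} and~\ref{module}, this is an element of $\widehat\La$ times a series of homogeneous elements of $\La_0$. Each of these is obtained by closing up diagrams that contain the factor $(\psi-2t)(\psi+t)S$, so it vanishes for $\sll_2$. By Lemma~\ref{ideal} it lies in $\mathfrak I$. Therefore $Q(\psi)E=0$.

Thus $\xi=\psi^2Q(\psi)S$ satisfies $\psi\xi=2t\xi$, and $G(x)=x^2(x-2t)Q(x)$ satisfies $G(\psi)S=0$. Since $G(-t)=-3t^3Q(-t)$, Lemma~\ref{inv} gives $\nabla\Pi=0$.

(2) The series $m_i$ starts in degree $i+3$. If $x$ is given degree $1$, then $\Delta$ starts in degree $18$ and $Q$ in degree $22$. So $\Pi$ starts in degree $3+22+2+22=49$.

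For $\sll_4$ we have $t=4$. The symmetric square has components of dimensions $1,15,20,84$, on which $\psi$ acts by $8,4,2,-2$ respectively. The lowest term of $m_i$ is the ordinary partial trace, so its value is
$$\frac2{15}\sum_{(a,d)}d\,a^{i+2}(a-8),\qquad(a,d)\in\{(4,15),(2,20),(-2,84)\}.$$
These are the moments of three distinct points with nonzero weights. So the lowest term of $\Delta(x)$ evaluates to a nonzero multiple of $(x-4)(x-2)(x+2)$. The lowest term of $m_1+tm_0$ evaluates to $\frac2{15}\sum d\,a^2(a-8)(a+4)$, a sum of three negative numbers. Hence the lowest term of $\Pi$ evaluates to a nonzero multiple of the projector on the trivial component.

(3) The element $\Pi$ is an integral combination of expressions built from $P$, from partial closures, and from exactly $49$ factors equal to $\psi$ or $t$. The factors $t$ and $m_i$ are realized by insertion on a strand. Now
$$\psi=\log Z(T),\qquad t=\pm\log Z(\vartheta),\qquad P=Z(\beta)Z(T)^{-1/2}.$$
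Truncate these three series after their $n$th term. The binomial series has coefficients in $\ZZ_p$, and each logarithm has coefficients in $p^{-\lfloor\log_pn\rfloor}\ZZ_p$. Partial closures, insertions and compositions of values of tangles are again values of tangles.
\end{proof}

\section{Trivalent graphs around an axis}\label{axis}

\subsection{The module $\Sk_n$}

Let $\GG=\sll_4(\ZZ_p)^{\oplus p}$, with the sum of the trace forms. This form is unimodular. For a Jacobi diagram $D$ of integral degree $j$, let $W(D)$ be $(p^Ch)^j$ times the tensor that $\GG$ assigns to $D$. By the choice of $C$, the composite $WZ$ sends each tangle with an even number of ends to a tensor with coefficients in $\kk$.

Fix an oriented straight line in $\mathbb R^3$, the axis. Let $\N$ be the free $\kk$--module on the isotopy classes of framed trivalent graphs in its complement. Circle components and the empty graph are allowed.

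A singular graph may have double points, between two edges or between an edge and the axis. Each stands for the difference of its two resolutions, with the sign chosen so that the lowest term of $Z$ has a chord there. The degree of a singular graph is its number of double points plus half its number of vertices. Let $\N_j$ be spanned by the products $h^e\Gamma$, where $\Gamma$ is a singular graph and $e+\deg\Gamma\geq j$.

For $n\ge49$, let $\R_n\subset\N$ be spanned by two kinds of elements.
\begin{enumerate}
\item[(a)] Combinations of graphs that agree outside a ball missing the axis, and inside it form a $\ZZ_p$--combination $\rho$ of tangles such that $Z(\rho)$ has only terms of degree greater than $n$.
\item[(b)] The elements $\Gamma\sqcup\Gamma_0-WZ(\Gamma_0)\,\Gamma$, where $\Gamma_0$ lies in a ball missing both $\Gamma$ and the axis.
\end{enumerate}
Put $\Sk_n=\N/(\N_{n+1}+\R_n)$, filtered by the images of the $\N_j$.

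To define $\Zb(\Gamma)$, take the Kontsevich integral of the union of $\Gamma$ and the axis, evaluate the closed components of each diagram by $W$, and project to $\Ab$. In degrees at most $n$ this kills $\N_{n+1}$ and $\R_n$, so it is defined on $\Sk_n$.

\subsection{The graded module}

\begin{proof}[Proof of Proposition~\ref{Pgr}]
We work in $\gr_j\Sk_n$. There we may change any crossing of a singular graph of degree $j$, including crossings with the axis. Take $N=n+1$ in Lemma~\ref{rel}, so that (R1)--(R4) give relations of type (a). Up to crossing changes, the four operators raised to the power $N$ are idempotent. So in $\gr_j$ the relations hold with $N=1$.

Relation (R1) says that curls can be removed. The class of a singular graph thus depends only on the abstract singular graph, the cyclic orders at its vertices, the order of its double points along the axis, and the signs at its double points. Relation (R2) is then AS.

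Consider a ball with four ends. Let $X_{12|34}$ be the class of two arcs $12$ and $34$ with a double point, and let $I_{12|34}$ be the class of the tangle with two vertices. Signs are chosen so that both have lowest term $f_{12a}f_{34a}$. Relations (R3) and (R4) read
$$I_{12|34}=X_{13|24}-X_{14|23},\qquad X_{12|34}+X_{23|14}+X_{31|24}=0.$$
Together they give $X_{12|34}=I_{12|34}$. So each double point between two edges can be replaced by a new edge, and IHX holds for the edges of the graph.

A component that has no double point on the axis can be moved into a separate ball. By (b), it can then be replaced by a scalar of at least the same degree. So $\gr_j$ is spanned by the classes of \emph{hairy graphs} times powers of $h$. A hairy graph is a union of trivalent graphs and circles, with ordered hairs attached to its edges and at least one hair on each component. Each hair represents a double point on the axis.

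Two more relations follow from isotopies. Sliding the axis past a vertex shows that the signed sum of the three ways to attach a hair next to that vertex is zero. The four-term relation for the axis and two edges shows that the difference of the two orders of two consecutive hairs is a commutator of one hair with a double point between those edges. Replace that double point by an edge and use the sliding relation. The commutator becomes a single hair on the new edge, and this is STU.

Now each diagram in $\J'(m)$ consists of a union of trivalent graphs and circles with rooted trees attached to its edges. Expand each tree as an iterated commutator of hairs along its edge. This expansion respects AS and IHX inside the trees, and IHX between two adjacent roots. It turns IHX between a root and a vertex into the sliding relation. The remaining relations are AS and IHX in the underlying graph. So we obtain a map on $\J'(m)$. It satisfies STU, because that relation is linear in $D$ and hairy graphs span $\J'(m)$.

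We have constructed a surjection $(\HH\otimes\kk)_j\to\gr_j\Sk_n$. The lowest term of $Z$ on the singular graph representing a hairy graph is that hairy graph. Proposition~\ref{PBW} finishes the proof.
\end{proof}

\subsection{The twisted trace}

Let $\sigma$ permute the $p$ summands of $\GG$ cyclically. It preserves the bracket and the form, so it commutes with $W(D)$ for every Jacobi diagram $D$.

Cut the complement of the axis along a half-plane. A graph $\Gamma$ becomes a tangle $U$ with $r$ ends on each side, which we bracket in the same way. Put
$$v(\Gamma)=\Tr\big(WZ(U)\circ\sigma^{\otimes r}\big)\in\kk,$$
the ordinary trace on $\GG^{\otimes r}$. Two cuts of isotopic graphs are related by isotopies of tangles and by replacing composites $U_1U_2$ with $U_2U_1$. So $v$ is well defined on $\N$. If $\Gamma$ lies in a ball, then $v(\Gamma)=WZ(\Gamma)$.

\begin{proof}[Proof of Proposition~\ref{Pv}]
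A ball missing the axis can be moved off the cut. Since $n\ge49$ and $h^{50}=0$, the map $v$ kills $\R_n$. We must show that $v(\N_{n+1})\subset p^{b_n}\kk$.

Each pair of vertices, and each double point between edges, contributes a factor $h$. So it suffices to treat a singular graph with at least $n-48$ double points, all on the axis.

Project the graph to a plane containing the axis. Let it cross the axis at $M$ points, which include the double points. For $\epsilon\in\{0,1\}^M$, let $\Gamma_\epsilon$ be the graph whose $i$th short strand passes behind the axis if $\epsilon_i=1$ and in front if $\epsilon_i=0$. Cut along the half-plane behind the axis. Then $\Gamma_\epsilon$ becomes
$$U_\epsilon=E_\epsilon\circ(1\otimes U).$$
Here $U$ is a fixed tangle with $2M$ upper ends, containing everything except the short strands. The tangle $E_\epsilon$ consists of the $M$ short strands, those with $\epsilon_i=1$ being cut in two. We bracket each group of ends from the left.

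If we delete from $E_\epsilon$ the strands outside a set $A$, the bracketed tangle that remains depends only on $\epsilon|_A$. By (Z3) we can therefore write
$$Z(E_\epsilon)=\sum_Az_A(\epsilon|_A),$$
where $z_A(\epsilon|_A)$ is a series of chord diagrams touching exactly the strands in $A$. Only sets with $|A|\le98$ contribute to $v$.

So $v(\Gamma_\epsilon)$ is a sum over $A$ of values of closed Jacobi diagrams of degree at most $49$. After the factor $(p^Ch)^{\deg}$ is included, their coefficients lie in $\kk$. In the term indexed by $A$, the dependence on $\epsilon_i$ for $i\notin A$ is only through the operator $\sigma^{\pm\epsilon_i}$ placed on the $i$th strand. Take the alternating sum over the resolutions of the double points. Each diagram then carries at least $(n-48)-98=n-146$ factors $\sigma^{\pm1}-1$, distributed over its edges and circles.

We have $(\sigma-1)^p\equiv0$ modulo $p$. So an edge with $e$ such factors carries an operator divisible by $p^{\lfloor e/p\rfloor}$. The trace of any power of $\sigma$ is divisible by $p$, so a circle with $e$ factors has value divisible by $p^{\lfloor e/p\rfloor+1}$. A closed diagram of degree at most $49$ has at most $147$ edges other than circles. Hence each term has valuation at least $(n-146)/p-147$.
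\end{proof}

\section{Comparison of the two invariants}

\subsection{The element $\kappa_n$}

\begin{proof}[Proof of Proposition~\ref{Pkappa}]
Take $\xi_n$ from Proposition~\ref{Pi}. Let $\Gamma^0$ be its closure inside a ball. Let $\Gamma^1$ be its closure with both strands running once around the axis. Put $\kappa_n=\Gamma^0-\Gamma^1$.

The two closures differ by one crossing change between the axis and the bundle of two strands, and we place this crossing next to $\xi_n$. By (Z1), the change inserts $e^{\pm\Omega}-1$, where $\Omega$ is the sum of the two chords from these strands to the axis. The composite of $\Omega$ with $\Pi$ is, up to sign, $\nabla\Pi$ with its leg $0$ on the axis. It vanishes, so $\Zb(\kappa_n)=0$.

Since $h^{50}=0$, we have $WZ(\xi_n)=p^{a_n}W(\Pi_{49})$, where $\Pi_{49}$ is the lowest term of $\Pi$. This term is a combination of connected diagrams. So $W(\Pi_{49})$ is a direct sum of $p$ equal endomorphisms of the blocks $\mathfrak g_i\otimes\mathfrak g_i$, where the $\mathfrak g_i$ are the summands of $\GG$, and it vanishes on the other blocks. The operator $\sigma\otimes\sigma$ permutes these $p$ blocks without fixing any, so $v(\Gamma^1)=0$. For $\Gamma^0$ only the lowest terms of the cups and caps contribute, so
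$$v(\Gamma^0)=p^{a_n}\Tr W(\Pi_{49})=p^{a_n+1}\,p^{49C}\tau\,h^{49}.$$
Take $\varepsilon=p^{49C}\tau$. The nonzero rational number $\tau$ does not depend on $p$, and $C=0$ for large $p$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{PBW} it suffices to treat $\Ab$. Suppose that $\Ab_j$ has no $p$--torsion for $j>j_0$, and let $p^e$ kill the $p$--primary torsion in degrees at most $j_0$. By Proposition~\ref{Pgr}, the kernel of $\gr_j\Zb$ is killed by $p^e$, and it is zero for $j>j_0+49$. So the kernel of $\Zb$ on $\Sk_n$ is killed by $p^{e'}$, where $e'=e(j_0+50)$ does not depend on $n$.

In particular $p^{e'}\kappa_n=0$. Propositions~\ref{Pv} and~\ref{Pkappa} give
$$e'+49\lfloor\log_pn\rfloor+1+\operatorname{ord}_p\varepsilon\ \geq\ b_n$$
for all $n\geq49$. This is absurd, since $b_n$ grows linearly with $n$.

Now let $p>200$ be so large that $\varepsilon$ is a unit, and take $n=200p$. If there were no $p$--torsion in degrees at most $n$, then $\Zb$ would be injective on $\Sk_n$ and $\kappa_n$ would vanish. We would get $50\ge b_n$, whereas $b_n=53$.
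\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
If the finitely generated group $\Ab_n$ has $p$--torsion, some homomorphism $w:\Ab_n\to\FF_p$ is nonzero on its torsion subgroup. Such a $w$ does not lift to $\ZZ$. If $w$ is the symbol of an invariant, that invariant is not the reduction of an integer-valued one of order at most $n$, since the symbol of the latter would lift $w$.
\end{proof}

\subsection{Concluding remarks}

\begin{Rq}
Close $\Pi_{49}$ with a bead on each of its two strands, and subtract the closure without beads. By Proposition~\ref{Pi} the difference lies in the kernel of the hair map. It is nonzero, as one sees by evaluating the beads to $\sigma$. The example of \cite{PM2} rests on Vogel's zero divisor, which is detected by ${\mathfrak D}_{2\,1,\alpha}$. This one is detected by an ordinary semisimple Lie algebra, and it is made of ladders, which is why its denominators can be controlled.
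\end{Rq}

\begin{Rq}
The graphs in $\Sk_n$ are an auxiliary device, and $v$ is not an invariant of knots. We do not know whether the torsion of Theorem~\ref{main} survives in the Vassiliev filtration of knots. So we do not know which alternative of Corollary~\ref{cor} holds.
\end{Rq}

\end{document}
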